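\documentclass[11pt,fleqn]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand{\veps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\lipnorm}[1]{\|#1\|_{\mathrm{Lip}}}
\newcommand{\reg}[1]{\|#1\|_{\mathrm{reg}}}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\title{Dimension Reduction beyond Hilbert Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Any $n$ points of Hilbert space embed almost isometrically in $O(\log n)$ dimensions. A general $n$-point metric needs polynomial dimension at constant distortion, even if the target norm may be chosen freely. We show that the classical uniformly convex spaces behave like Hilbert space in this respect:
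\begin{quote}
\emph{Every $n$-point subset of a Schatten class $S_p$, $1<p<\infty$, or of a uniformly convex Banach lattice, embeds with distortion $1+\veps$ into a normed space of dimension $(\veps^{-1}\log n)^{O(1)}$.}
\end{quote}
The embedding is necessarily nonlinear. Among spaces that are uniformly smooth of power type, we characterize those with this property by a linear Riesz--Thorin inequality. The method extends to snowflakes in every space that has a $1$-unconditional basis and finite cotype.
\end{abstract}

\section{Introduction}

Dimension reduction asks for a faithful copy of a finite metric space inside a normed space of small dimension. The model result concerns Hilbert space.

\begin{theorem}[Johnson and Lindenstrauss \cite{JL84}]
For $0<\veps<1$, any $n$ points of $\ell_2$ embed with distortion $1+\veps$ into $\ell_2^k$, where $k=O(\veps^{-2}\log n)$.
\end{theorem}

Here a map $\Phi$ has \emph{distortion} $D$ if, after rescaling, $d(x,y)\le\|\Phi(x)-\Phi(y)\|\le D\,d(x,y)$ for all $x,y$.

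Gottlieb and Krauthgamer \cite{GK} used nonlinear maps to go past this lemma in two directions. They replaced $\log n$ by the intrinsic dimension of the data, and they treated data outside Hilbert space. In both cases the embedded metric is the \emph{snowflake} $d^\alpha$, $0<\alpha<1$. In the first direction the snowflake cannot be removed, because the Lang--Plaut problem has a negative answer \cite{Ope26a}. We pursue the second direction, and our main result needs no snowflake.

Outside Hilbert space it is natural to let the target norm depend on the data. For a Banach space $X$, let $k_X(n,\veps)$ be the least $k$ such that every set of at most $n$ points in $X$ embeds with distortion $1+\veps$ into some real normed space of dimension at most $k$. Bounds of this kind have been studied since \cite{JL84,JLS87}; see \cite{LMN05} and the survey \cite{Nao18}. The freedom to choose the norm does not make the problem trivial. Matou\v sek \cite{Mat96} showed that some $n$-point metrics need dimension $n^{\Omega(1/D)}$ at constant distortion $D$ in every normed space.

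\begin{question}\label{q}
Which Banach spaces $X$ satisfy $k_X(n,\veps)\le(\veps^{-1}\log n)^{O(1)}$?
\end{question}

Linear maps are of little help. Let $m$ be a power of $2$, and take the origin, the basis vectors $e_i$ and the rows $w_j$ of a Hadamard matrix in $\ell_p^m$. Every linear map $L$ into Hilbert space satisfies $\frac1m\sum_j\|Lw_j\|^2=\sum_i\|Le_i\|^2$. By John's theorem, a linear embedding of these points with distortion $D$ into a $k$-dimensional normed space therefore has $k\ge m^{|2/p-1|}/D^2$ (compare \cite{CS02,LMN05}).

\subsection{Results and Techniques}

Throughout, $n\ge4$ and $0<\veps\le\frac12$, and $\log$ is to base $2$. Complex spaces are regarded as real ones when we embed their subsets.

\paragraph{Polylogarithmic dimension.}
A space is \emph{$\theta$-Hilbertian} if it is a complex interpolation space $[X_0,H]_\theta$, where $X_0$ is any Banach space, $H$ is a Hilbert space and $0<\theta\le1$. For $1<p<\infty$ put $p^*=\max\{p,p/(p-1)\}$. Then $L_p$, the Schatten class $S_p$ and the noncommutative $L_p$ spaces are $(2/p^*)$-Hilbertian \cite{BL76,PX03}. Every uniformly convex Banach lattice also falls under the next theorem, for some $\theta>0$ \cite{Pis79}.

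\begin{theorem}\label{thm:main}
If $X$ is isomorphic to a subspace of a $\theta$-Hilbertian space, then
\[
 k_X(n,\veps)\le\Big(\frac{C\log n}{\veps}\Big)^{2/\theta}\log n,
\]
where $C$ depends only on the isomorphism constant. In particular, every $n$-point subset of $S_p$ or $L_p$, $1<p<\infty$, embeds with distortion $1+\veps$ into a normed space of dimension $(C\veps^{-1}\log n)^{p^*}\log n$, with $C$ absolute.
\end{theorem}

\paragraph{A characterization.}
Let $T$ be a real $N\times N$ matrix. Write $\|T\|$ for its operator norm on $\ell_2^N$, and $\reg T$ for the operator norm of the matrix $(|T_{ij}|)$. Let $T_X$ be the operator $(x_j)_j\mapsto(\sum_jT_{ij}x_j)_i$ on $\ell_2^N(X)$. A space is \emph{uniformly smooth of power type} if its modulus of smoothness is $O(\tau^s)$ for some $s>1$. Every uniformly convex space has an equivalent norm of this kind \cite{Pis75}. For such norms we answer Question~\ref{q} in linear terms.

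\begin{theorem}\label{thm:char}
Let $X$ be uniformly smooth of power type. The following are equivalent.
\begin{enumerate}
\item[(a)] There is $C$ such that $k_X(n,\veps)\le(\veps^{-1}\log n)^C$ for all $n,\veps$.
\item[(b)] There are $C$ and $\theta\in(0,1]$ such that, for all $N\ge2$ and all real $N\times N$ matrices $T$,
\[
 \|T_X\|\le(C\log N)^C\,\|T\|^\theta\,\reg T^{1-\theta}.
\]
\end{enumerate}
The implication (b)$\Rightarrow$(a) holds in every Banach space.
\end{theorem}

\paragraph{Extension to $\ell_1$ and $\ell_\infty$.}
Section~\ref{sec:ext} treats $\ell_1$-like data and the target $\ell_\infty$. A space with a $1$-unconditional basis has polylogarithmic dimension reduction for snowflakes exactly when it has finite cotype (Theorem~\ref{thm:snow}). For $2<p<\infty$, subsets of $L_p$ and $S_p$ embed into $\ell_\infty^k$ with distortion $O_p((\log n/\log k)^{1-1/p})$ (Theorem~\ref{thm:linf}). For general metrics the exponent is $1$.

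\paragraph{Technical contribution.}
We compress the slopes of the norming functionals rather than the points. For each pair of points choose a norming functional, and record its slope across every pair. In the spaces above, the matrix of slopes is entrywise close to a matrix of low rank. A row of the low-rank matrix need not be the list of slopes of any function. We turn it into a function by summing along a random tree. This operation is linear in the row, so the rank does not increase, and it enlarges errors by only a factor $O(\log n)$. The sums along the trees also make the final map nonlinear in the points. For the converse, smoothness forces a nearly norming Lipschitz function to behave like a linear functional near the midpoint of the pair.

\paragraph{What is not proved.}
The target norm in Theorem~\ref{thm:main} depends on the data, and the exponent is not optimized. The theorem does not cover $\ell_1$ or $S_1$, and we do not determine the optimal dimension for embeddings of $\ell_1$ into $\ell_1^k$. We do not know whether every uniformly convex space satisfies condition (b). This is a variant of Pisier's question on interpolation and uniform convexity \cite{Pis10}.

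\subsection{Related work}

Table~\ref{tab} compares the upper bounds. The closest result known to us is the recent embedding of $n$-point subsets of $L_p$ into $\ell_p^{n^{o(1)}}$ \cite{Ope26b}. It keeps the norm, while Theorem~\ref{thm:main} changes the norm and reaches polylogarithmic dimension. For $S_p$ with $p\ne2$ we know of no earlier subpolynomial bound at constant distortion, in any target norm. Lower bounds for a prescribed class of targets appear in \cite{BC05} for $\ell_1$, in \cite{NPS20} for $S_1$, and in \cite{NR26} for $\ell_p$, $p>2$. Bartal and Gottlieb \cite{BG16} improved the snowflake bounds of \cite{GK} for $1\le p<2$.

\begin{table}[ht]
\centering\small
\begin{tabular}{|l|ll|ll|}
\hline
Reference & Origin & Target & Distortion & Dimension\\
\hline\hline
\cite{JL84} & $\ell_2$ & $\ell_2$ & $1+\veps$ & $O(\veps^{-2}\log n)$\\
\cite{Mat96} & any metric & $\ell_\infty$ & $D$ & $n^{O(1/D)}(\log n)^{O(1)}$\\
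from \cite{CNR24} & $L_p$, $1\le p\le2$ & $\ell_\infty$ & $D$ & $n^{O(1/D^2)}(\log n)^{O(1)}$\\
\cite{Ope26b} & $L_p$, $1<p<\infty$ & $\ell_p$ & fixed $D>1$ & $n^{o(1)}$\\
Theorem~\ref{thm:main} & $L_p,S_p$, $1<p<\infty$ & some norm & $1+\veps$ & $(C\veps^{-1}\log n)^{p^*}\log n$\\
Theorem~\ref{thm:linf} & $L_p,S_p$, $2<p<\infty$ & $\ell_\infty$ & $D$ & $n^{O_p(D^{-p/(p-1)})}(\log n)^{O(1)}$\\
\hline
\end{tabular}
\caption{Upper bounds for $n$-point sets.}\label{tab}
\end{table}

Several ingredients are borrowed. Inequalities like (b), without the logarithm, are the subject of Pisier's memoir \cite{Pis10}. The passage from Hilbertian factorization to low rank is due to Lee and Shraibman \cite{LS09}. Summing along random trees is the standard way to complement a Lipschitz-free space in $\ell_1$ \cite{BMSZ22}. As far as we recall, \cite{Ope26b} also corrects approximate gradients by a linear projection, built there from electrical flows. Section~\ref{sec:linf} combines the localized Mazur maps of \cite{BG19,NR25} with the volume scales of measured descent \cite{KLMN05}.

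\subsection{Applications}

Condition (a) is an almost isometric statement about finite sets, whereas condition (b) is linear and isomorphic. Their equivalence shows that, starting from a space of power-type smoothness, polylogarithmic dimension reduction survives renorming, duality and taking quotients. The proof of the equivalence also gives lower bounds valid for every target norm. For $\ell_p$ with $p>2$, the exponent of $1/\veps$ in Theorem~\ref{thm:main} is optimal up to a factor of $2$. Both consequences are proved in Section~\ref{sec:app}.

\section{Preliminaries and tools}

\paragraph{Duality matrices.}
A \emph{duality matrix} of $X$ is a matrix $M_{ij}=a_i(u_j)$, where the $u_j$ lie in the unit ball of $X$ and the $a_i$ lie in the unit ball of its real dual. Let $R_X(N,\delta)$ be the least $k$ such that every $N\times N$ duality matrix is within $\delta$, in every entry, of a real matrix of rank at most $k$. It is nondecreasing in $N$ and nonincreasing in $\delta$.

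\paragraph{Interpolation.}
We use the inequality
\begin{equation}\label{eq:rt}
 \|T_X\|\le A\,\|T\|^\theta\,\reg T^{1-\theta}.
\end{equation}
It holds with $A=1$, for matrices of every size, when $X=[X_0,H]_\theta$. Indeed, $\|T_{X_0}\|\le\reg T$ by the triangle inequality, $\|T_H\|=\|T\|$, and $\ell_2^N(X)=[\ell_2^N(X_0),\ell_2^N(H)]_\theta$ isometrically \cite[Theorem 5.1.2]{BL76}. The inequality passes to subspaces. An isomorphism multiplies $A$ by at most its distortion.

Pisier \cite{Pis79} proved that a Banach lattice which is $s$-convex and $t$-concave, with $1<s\le t<\infty$, has an equivalent norm whose complexification is $\theta$-Hilbertian for some $\theta>0$. Such a lattice therefore satisfies \eqref{eq:rt}. Uniformly convex lattices are of this kind \cite[Section 1.f]{LT79}.

\paragraph{Hilbertian factorization.}
Let $\mathcal K$ be the compact convex set of $N\times N$ matrices $(\ip{p_i}{q_j})$, where $p_i,q_j$ lie in the unit ball of a real Hilbert space. Write $\ip BM=\sum_{ij}B_{ij}M_{ij}$. We need three standard facts.
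\begin{enumerate}
\item[(F1)] If $g=\max_{K\in\mathcal K}\ip BK$, then there are probability vectors $\alpha',\beta'$ such that, for all $s,t\in\R^N$,
\[
 \sum_{ij}B_{ij}s_it_j\le g\Big(\sum_i\alpha'_is_i^2\Big)^{1/2}\Big(\sum_j\beta'_jt_j^2\Big)^{1/2}.
\]
This is semidefinite duality.
\item[(F2)] For $N\ge2$ and $0<\eta\le1$, every $K\in\mathcal K$ is entrywise within $\eta$ of a matrix of rank $O(\eta^{-2}\log N)$. This follows from the linear Johnson--Lindenstrauss lemma by polarization.
\item[(F3)] A matrix of rank at most $k$ with entries in $[-1,1]$ belongs to $\sqrt k\,\mathcal K$. This follows from John's theorem.
\end{enumerate}

\paragraph{Random trees.}
For a tree $\mathcal T$ whose vertex set is a metric space $(S,d)$, give each edge $\{u,v\}$ the length $d(u,v)$. Let $d_{\mathcal T}$ be the resulting path metric.

\begin{theorem}[\cite{FRT04}, with Steiner points removed by \cite{Gup01}]\label{thm:frt}
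There is an absolute constant $c_0\ge1$ such that every $n$-point metric space carries a random tree $\mathcal T$ with $\E\,d_{\mathcal T}(x,y)\le c_0(\log n)\,d(x,y)$ for all $x,y$.
\end{theorem}

\paragraph{Padded partitions.}
Balls $B(x,t)$ are closed, and $P(x)$ denotes the cluster of a partition $P$ that contains $x$.

\begin{theorem}[Mendel and Naor \cite{MN07}]\label{thm:pad}
For every $\Delta>0$, an $n$-point metric space has a random partition $P$ into clusters of diameter at most $\Delta$ such that $\Pr[B(x,t)\subseteq P(x)]\ge n^{-16t/\Delta}$ for all $x$ and all $0<t\le\Delta/8$.
\end{theorem}

\section{Dimension Reduction via Approximate Rank}

We first reduce the metric problem to a problem about matrices, in an arbitrary Banach space. We then solve the matrix problem under \eqref{eq:rt}, and finally reverse the reduction in smooth spaces.

\begin{theorem}\label{thm:rank}
Every Banach space $X$ satisfies
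\[
 k_X(n,\veps)\le R_X\Big(n^2,\frac{\veps}{3c_0\log n}\Big).
\]
\end{theorem}

\subsection{The embedding}

Let $S\subset X$ have $n$ points, adding points if necessary. Fix $x_0\in S$ and put $d(x,y)=\|x-y\|$. Let $\delta=\veps/(3c_0\log n)$ and $k=R_X(n^2,\delta)$. Orient each pair of distinct points arbitrarily, and let $\mathcal E$ be the set of oriented pairs.

\begin{description}
\item[Step 1 (Slopes):]
For $e=(x,y)\in\mathcal E$ put $u_e=(x-y)/d(x,y)$, and choose a unit functional $a_e$ with $a_e(u_e)=1$. Form the duality matrix $M_{e,e'}=a_e(u_{e'})$.

\item[Step 2 (Rank Reduction):]
Choose a matrix $\tilde M$ of rank at most $k$ with $|\tilde M_{e,e'}-M_{e,e'}|\le\delta$ for all $e,e'$. Let $\omega_e$ be the antisymmetric function on $S\times S$ given by
\[
 \omega_e(x,y)=d(x,y)\,\tilde M_{e,(x,y)},\qquad (x,y)\in\mathcal E.
\]

\item[Step 3 (Integration):]
Take the random tree of Theorem~\ref{thm:frt}. For antisymmetric $\omega$ define
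\[
 \Pi\omega(x)=\E\sum_{i=1}^{m}\omega(z_{i-1},z_i),
\]
where $x=z_0,z_1,\dots,z_m=x_0$ is the path from $x$ to $x_0$ in the tree. Put $f_e=\Pi\omega_e$.

\item[Step 4 (Choice of Norm):]
Let $V$ be the linear span of the functions $f_e$, equipped with the Lipschitz norm $\lipnorm f=\max_{x\ne y}|f(x)-f(y)|/d(x,y)$. This is a norm, since all functions in $V$ vanish at $x_0$. Define $\Phi:S\to V^*$ by $\Phi(x)(f)=f(x)$.
\end{description}

\subsection{Proof of Theorem \ref{thm:rank}}

\begin{lemma}\label{lem:int}
The operator $\Pi$ is linear and has the following properties.
\begin{enumerate}
\item[(i)] If $\omega(x,y)=f(x)-f(y)$ for a function $f$, then $\Pi\omega=f-f(x_0)$.
\item[(ii)] If $|\omega(x,y)|\le\delta\,d(x,y)$ for all $x,y$, then $\lipnorm{\Pi\omega}\le c_0\delta\log n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Linearity is clear, and in (i) the sum telescopes for each tree. For (ii), fix a tree and subtract the sum for $y$ from the sum for $x$. The common part of the two paths cancels. By antisymmetry, what remains is the sum of $\omega$ along the path from $x$ to $y$. Its absolute value is at most $\delta\,d_{\mathcal T}(x,y)$. Now take expectations.
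\end{proof}

\paragraph{Dimension.}
The function $f_e$ is the image of row $e$ of $\tilde M$ under a linear map that does not depend on $e$. Hence $\dim V\le k$.

\paragraph{Distortion.}
By the definition of the dual norm, $\|\Phi(x)-\Phi(y)\|\le d(x,y)$ for all $x,y$.

For the lower bound, put $\omega^0_e(x,y)=a_e(x)-a_e(y)$. If $(x,y)\in\mathcal E$, this equals $d(x,y)M_{e,(x,y)}$. Therefore $|\omega_e(x,y)-\omega^0_e(x,y)|\le\delta\,d(x,y)$ for all $x,y$. Lemma~\ref{lem:int} gives
\[
 f_e=a_e-a_e(x_0)+\Pi(\omega_e-\omega^0_e),\qquad
 \lipnorm{\Pi(\omega_e-\omega^0_e)}\le\veps/3.
\]
Thus $\lipnorm{f_e}\le1+\veps/3$, and for $e=(x,y)$ we have $f_e(x)-f_e(y)\ge(1-\veps/3)\,d(x,y)$. Consequently
\[
 \|\Phi(x)-\Phi(y)\|\ge\frac{1-\veps/3}{1+\veps/3}\,d(x,y)\ge\frac{d(x,y)}{1+\veps}.
\]
This proves Theorem~\ref{thm:rank}.\qed

\subsection{Bounding the approximate rank}

\begin{lemma}\label{lem:factor}
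Let $N\ge2$, $A\ge1$ and $0<\delta\le1$. If $X$ satisfies \eqref{eq:rt} for all $N\times N$ matrices, then
\[
 R_X(N,2\delta)=O\big((2A/\delta)^{2/\theta}\log N\big).
\]
\end{lemma}

\begin{proof}
Let $M_{ij}=a_i(u_j)$ be a duality matrix, and put $\Gamma=\delta(2A/\delta)^{1/\theta}$. Then $\Gamma^\theta\delta^{1-\theta}=2A$. We claim that $M$ is entrywise within $\delta$ of $\Gamma K$ for some $K\in\mathcal K$. The lemma follows from this claim and (F2) with $\eta=\delta/\Gamma$.

Suppose the claim fails. Separating $M$ from the compact convex set $\Gamma\mathcal K+[-\delta,\delta]^{N\times N}$ gives a nonzero matrix $B$ with
\begin{equation}\label{eq:sep}
 \ip BM>\Gamma g+\delta b,\qquad g=\max_{K\in\mathcal K}\ip BK,\qquad b=\sum_{ij}|B_{ij}|.
\end{equation}
Take $\alpha',\beta'$ from (F1). Define two more probability vectors by $\alpha''_i=\sum_j|B_{ij}|/b$ and $\beta''_j=\sum_i|B_{ij}|/b$. By Cauchy--Schwarz, for all $s,t\in\R^N$,
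\begin{equation}\label{eq:cs}
 \sum_{ij}|B_{ij}|s_it_j\le b\Big(\sum_i\alpha''_is_i^2\Big)^{1/2}\Big(\sum_j\beta''_jt_j^2\Big)^{1/2}.
\end{equation}
Put $\alpha=(\alpha'+\alpha'')/2$, $\beta=(\beta'+\beta'')/2$ and $T_{ij}=B_{ij}/\sqrt{\alpha_i\beta_j}$. If $\alpha_i\beta_j=0$, then $B_{ij}=0$, and we set $T_{ij}=0$. Since $\alpha',\alpha''\le2\alpha$ and $\beta',\beta''\le2\beta$, fact (F1) gives $\|T\|\le2g$, and \eqref{eq:cs} gives $\reg T\le2b$.

The sequences $(\sqrt{\alpha_i}\,a_i)_i$ and $(\sqrt{\beta_j}\,u_j)_j$ lie in the unit balls of $\ell_2^N(X^*)$ and $\ell_2^N(X)$. Hence
\begin{align*}
 \ip BM&=\sum_{ij}T_{ij}\sqrt{\alpha_i\beta_j}\,a_i(u_j)\le\|T_X\|\\
 &\le2A\,g^\theta b^{1-\theta}=(\Gamma g)^\theta(\delta b)^{1-\theta}\le\Gamma g+\delta b,
\end{align*}
which contradicts \eqref{eq:sep}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, and of (b)$\Rightarrow$(a) in Theorem~\ref{thm:char}]
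Apply Theorem~\ref{thm:rank}, and then Lemma~\ref{lem:factor} with $N=n^2$ and $\delta=\veps/(6c_0\log n)$. This gives
\[
 k_X(n,\veps)=O\Big(\big(12c_0A\,\veps^{-1}\log n\big)^{2/\theta}\log n\Big).
\]
Under the hypothesis of Theorem~\ref{thm:main}, $A$ is the isomorphism constant. Under (b) we may take $A=(2C\log n)^C$.
\end{proof}

\subsection{The converse}

The modulus of smoothness of $X$ is
\[
 \sigma(\tau)=\sup\Big\{\tfrac12\big(\|y+\tau u\|+\|y-\tau u\|\big)-1:\ \|y\|=1,\ \|u\|\le1\Big\}.
\]

\begin{lemma}\label{lem:conv}
If $X$ is uniformly smooth, then for all $N\ge1$ and $\tau>0$,
\[
 R_X\Big(N,\frac{2(\veps+\sigma(\tau))}{\tau}\Big)\le k_X(3N+1,\veps).
\]
\end{lemma}

\begin{proof}
Let $M_{ij}=a_i(u_j)$ be a duality matrix. Multiplying rows by factors in $[0,1]$ increases neither the rank nor the error, so we may assume $\|a_i\|=1$. A uniformly smooth space is reflexive, so there are unit vectors $y_i$ with $a_i(y_i)=1$. We have $\|y_i\mp\tau u_j\|\ge1\mp\tau M_{ij}$. The definition of $\sigma$ then yields
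\begin{equation}\label{eq:smooth}
 \|y_i\pm\tau u_j\|\le1\pm\tau M_{ij}+2\sigma(\tau).
\end{equation}

Embed the set $\{0\}\cup\{\pm y_i\}_i\cup\{\tau u_j\}_j$ by a map $\Phi$ into a normed space of dimension at most $k=k_X(3N+1,\veps)$. Normalize $\Phi$ to be noncontracting and $(1+\veps)$-Lipschitz, with $\Phi(0)=0$. Let $b_i$ be a unit functional that norms $\Phi(y_i)-\Phi(-y_i)$, and put $f_i=b_i\circ\Phi$. Then $f_i(y_i)-f_i(-y_i)\ge2$ and $|f_i(\pm y_i)|\le1+\veps$. It follows that $f_i(y_i)\ge1-\veps$ and $f_i(-y_i)\le-1+\veps$. By \eqref{eq:smooth},
\begin{align*}
 f_i(\tau u_j)&\ge f_i(y_i)-(1+\veps)\|y_i-\tau u_j\|
 \ge(1+\veps)\big(\tau M_{ij}-2\sigma(\tau)\big)-2\veps,\\
 f_i(\tau u_j)&\le f_i(-y_i)+(1+\veps)\|y_i+\tau u_j\|
 \le(1+\veps)\big(\tau M_{ij}+2\sigma(\tau)\big)+2\veps.
\end{align*}
The matrix $\tilde M_{ij}=b_i(\Phi(\tau u_j))/((1+\veps)\tau)$ has rank at most $k$. By the last two estimates, it is entrywise within $2(\veps+\sigma(\tau))/\tau$ of $M$.
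\end{proof}

\begin{proof}[Proof of (a)$\Rightarrow$(b) in Theorem~\ref{thm:char}]
Suppose $\sigma(\tau)\le C_0\tau^s$ with $C_0\ge1$ and $s>1$. Given $0<\delta\le1$, take $\tau=(\delta/4C_0)^{1/(s-1)}$ and $\veps=\delta\tau/4$. Then $2(\veps+\sigma(\tau))/\tau\le\delta$. By Lemma~\ref{lem:conv} and (a), there is $C_1\ge1$ such that
\[
 R_X(N,\delta)\le k:=(C_1\delta^{-1}\log N)^{C_1}\qquad(N\ge2,\ 0<\delta\le1).
\]

Fix $T\ne0$. Put $\theta=1/(1+C_1/2)$ and $\delta=(\|T\|/\reg T)^\theta\le1$. The norm $\|T_X\|$ is the supremum of
\[
 \sum_{ij}T_{ij}s_it_jM_{ij}
\]
over duality matrices $M$ and nonnegative unit vectors $s,t\in\ell_2^N$. Write $M=\tilde M+Q$, where $\tilde M$ has rank at most $k$ and $|Q_{ij}|\le\delta$. The entries of $\tilde M$ lie in $[-2,2]$, so $\tilde M\in2\sqrt k\,\mathcal K$ by (F3). Since $\|T_H\|=\|T\|$ for Hilbert spaces $H$, the contribution of $\tilde M$ to the sum is at most $2\sqrt k\,\|T\|$. The contribution of $Q$ is at most $\delta\reg T$. Our choice of $\theta$ gives $\delta^{-C_1/2}\|T\|=\delta\reg T$. Therefore
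\[
 \|T_X\|\le\big(2(C_1\log N)^{C_1/2}+1\big)\,\|T\|^\theta\,\reg T^{1-\theta}.\qedhere
\]
\end{proof}

\section{Extension to $\ell_1$ and $\ell_\infty$}\label{sec:ext}

\subsection{Snowflake embedding}

The space $\ell_1$ is not $\theta$-Hilbertian for any $\theta>0$. Its snowflakes do embed in such a space, and the same is true for a much larger class.

\begin{theorem}\label{thm:snow}
Let $X$ be a real Banach space with a $1$-unconditional basis, and fix $0<\alpha<1$. The following are equivalent.
\begin{enumerate}
\item[(a)] $X$ has finite cotype.
\item[(b)] There is $C$ such that, for all $n,\veps$ and every $n$-point set $S\subset X$, the metric $\|x-y\|^\alpha$ on $S$ embeds with distortion $1+\veps$ into a normed space of dimension at most $(\veps^{-1}\log n)^C$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (a). Then $X$ is $q$-concave for some $q<\infty$ \cite[Section 1.f]{LT79}. Let $(e_i)$ be the basis. Let $Z$ be the Banach lattice of sequences $z=(z_i)$, $z_i\in\ell_2$, with norm
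\[
 \|z\|_Z=\Big\|\sum_i\|z_i\|_2^{1/\alpha}e_i\Big\|_X^\alpha.
\]
The $(1/\alpha)$-convexification of $X$ is $(1/\alpha)$-convex and $(q/\alpha)$-concave. By Minkowski's inequality in each copy of $\ell_2$, the lattice $Z$ is $\min\{1/\alpha,2\}$-convex and $\max\{q/\alpha,2\}$-concave. By Pisier's theorem, Theorem~\ref{thm:main} applies to $Z$.

There is a map $h:\R\to\ell_2$ with $h(0)=0$ and $\|h(s)-h(t)\|_2=|s-t|^\alpha$ \cite{Sch38}. Apply it coordinatewise, as in \cite{MN04}. The map $H(\sum_ix_ie_i)=(h(x_i))_i$ satisfies $\|H(x)-H(y)\|_Z=\|x-y\|_X^\alpha$. This proves (b).

If (a) fails, then $X$ contains every $\ell_\infty^n$ with distortion $2$ \cite{MP76}. It therefore contains, with distortion $2$, the path metrics of $n$-vertex expanders of bounded degree. Consider any map from such an expander into a $k$-dimensional normed space. By Naor's inequality \cite{Nao17}, the root mean square distance over all pairs is at most $O(\log(k+1))$ times the root mean square distance over the edges. For a constant-distortion embedding of the snowflake, this ratio is $\Omega((\log n)^\alpha)$. Hence $k\ge\exp(\Omega((\log n)^\alpha))$, and (b) fails.
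\end{proof}

\subsection{Embedding into $\ell_\infty$}\label{sec:linf}

If the target must be $\ell_\infty^k$, then constant distortion needs polynomial dimension even for Euclidean data. One can still improve on the exponent for general metrics.

\begin{theorem}\label{thm:linf}
Let $2<p<\infty$ and $C\log^3n\le k\le n$, where $C$ is an absolute constant. Every $n$-point subset $S$ of $L_p$ or $S_p$ embeds into $\ell_\infty^k$ with distortion $O_p\big((\log n/\log k)^{1-1/p}\big)$.
\end{theorem}

We use the Mazur map $\mu$ from the unit ball of the space into Hilbert space. For some $K=K(p)\ge1$ it satisfies
\begin{equation}\label{eq:mazur}
 K^{-1}\|x-y\|^{p/2}\le\|\mu(x)-\mu(y)\|\le K\|x-y\|;
\end{equation}
see \cite[Chapter 9]{BL00} for $L_p$ and \cite{Ric15} for $S_p$. Fix $1\le q\le\ln n$, and put $L=(\ln n)/q$ and $D=L^{1-1/p}$.

\begin{lemma}\label{lem:scale}
There is $c_p>0$ such that, for each $s>0$, some random $1$-Lipschitz function $\varphi_s:S\to[0,s]$ satisfies
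\[
 \Pr\big[\varphi_s(x)\ge c_ps/D\text{ and }\varphi_s(y)=0\big]\ge e^{-9q}
 \qquad\text{whenever }d(x,y)\ge s.
\]
\end{lemma}

\begin{proof}
Rescale so that $s=1$. Put $R=L^{1/p}$, so that $RD=L$. Put also
\[
 t=\frac{(8R)^{1-p/2}}{10K^2\sqrt L}=\frac{8^{1-p/2}}{10K^2}\cdot\frac1D\le\frac1D.
\]
Take the partition $P$ of Theorem~\ref{thm:pad} with $\Delta=8R$. Since $t\le1\le R$, we have $B(x,t)\subseteq P(x)$ with probability at least $n^{-2/(RD)}=e^{-2q}$.

In each cluster $U$ choose a point $z_U$, and define $v_z=8R\,\mu((z-z_U)/8R)$ for $z\in U$. Let $g$ be a standard Gaussian vector in the real span of these vectors, and put
\[
 h_U(z)=\frac{\ip g{v_z}}{10K\sqrt{\ln n}}.
\]
By \eqref{eq:mazur} and a union bound, $h_U$ is $1$-Lipschitz except with probability $n^{-48}\le e^{-48q}$. In that exceptional case replace it by $0$.

If $x,y\in U$ and $d(x,y)\ge1$, then $\|v_x-v_y\|\ge K^{-1}(8R)^{1-p/2}$. A standard Gaussian has absolute value at least $\sqrt q$ with probability at least $e^{-3q}$. Hence $|h_U(x)-h_U(y)|\ge t$ with probability at least $e^{-3q}-e^{-48q}\ge e^{-4q}$.

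Choose $\tau$ uniformly in $[0,t]$, and choose independent fair bits $\xi_{U,j}\in\{0,1\}$ for all clusters $U$ and integers $j$. For $z\in U$ define
\[
 \varphi_1(z)=\min\Big\{\xi_{U,\lfloor(h_U(z)+\tau)/t\rfloor}\,
 \dist\big(h_U(z)+\tau,\,t\mathbb Z\big),\ \ d(z,S\setminus U)\Big\}.
\]
This function is $1$-Lipschitz on each cluster. It is also $1$-Lipschitz across clusters, because $0\le\varphi_1(z)\le d(z,S\setminus U)$.

Let $d(x,y)\ge1$ and $U=P(x)$. With probability at least $e^{-6q}$, we have $B(x,t)\subseteq U$ and either $y\notin U$ or $|h_U(x)-h_U(y)|\ge t$. In this event $x$ and $y$ use different bits. With conditional probability $1/8$, the bit of $x$ is $1$, the bit of $y$ is $0$, and $\dist(h_U(x)+\tau,t\mathbb Z)\ge t/4$. Then $\varphi_1(x)\ge t/4$ and $\varphi_1(y)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linf}]
For integers $0\le i<\log n$, let $r_i(x)=\min\{r:|B(x,r)|>2^i\}$. This is a positive $1$-Lipschitz function on $S$. Let $\chi:\R\to[0,1]$ be $6$-Lipschitz, equal to $1$ on $[1/3,3]$, and zero outside $(1/6,6)$. With independent random signs $\zeta_s$, put
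\[
 F_i(x)=\sum_{s\in2^{\mathbb Z}}\zeta_s\,\chi\big(r_i(x)/s\big)\,\varphi_s(x).
\]
Each term is $7$-Lipschitz, and at most six terms are nonzero at any point. Thus $F_i$ is $84$-Lipschitz.

Let $s\le d(x,y)<2s$ with $s\in2^{\mathbb Z}$. The balls $B(x,s/3)$ and $B(y,s/3)$ are disjoint, and we may assume that the first has no more points than the second. Then $|B(x,3s)|\ge2|B(x,s/3)|$. Hence some $i$ satisfies $|B(x,s/3)|\le2^i<|B(x,3s)|$, and for this $i$ we have $\chi(r_i(x)/s)=1$. By Lemma~\ref{lem:scale} and the symmetry of $\zeta_s$,
\[
 \Pr\big[|F_i(x)-F_i(y)|\ge c_ps/D\big]\ge e^{-9q}/2.
\]

Take $\lceil4e^{9q}\ln n\rceil$ independent copies of each $F_i$ as coordinates. A given pair is separated by none of them with probability at most $n^{-2}$. So some outcome has distortion $O_p(D)$ and uses $O(e^{9q}\log^2n)$ coordinates. Choose $q=\max\{1,(\ln k)/27\}$. For a large enough absolute constant $C$, the number of coordinates is at most $k$.
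\end{proof}

\section{Applications}\label{sec:app}

\paragraph{Renorming and duality.}

\begin{corollary}
Let $X$ be uniformly smooth of power type, and suppose that $k_X(n,\veps)\le(\veps^{-1}\log n)^{O(1)}$. Then a bound of the same form holds for every space isomorphic to $X^*$, to $L_2(X)$, or to a subspace or quotient of $X$.
\end{corollary}

\begin{proof}
The space $X$ satisfies condition (b) of Theorem~\ref{thm:char}. This condition is isomorphically invariant. It passes to subspaces by restriction, to quotients by lifting, to $X^*$ by transposing $T$, and to $L_2(X)$ by Fubini's theorem. In every Banach space it implies (a).
\end{proof}

\paragraph{A lower bound for every target norm.}

\begin{corollary}
For $2<p<\infty$ and $n\ge\veps^{-p/2}$, we have $k_{\ell_p}(n,\veps)\ge\frac38(64p\veps)^{-p/2}$.
\end{corollary}

\begin{proof}
We may assume $(64p\veps)^{-p/2}\ge1$. Let $m$ be the largest power of $2$ not exceeding this number, and let $W$ be an $m\times m$ Hadamard matrix. Then $m^{-1/p}W$ is a duality matrix of $\ell_p$: apply the coordinate functionals to the normalized columns of $W$. All singular values of $W$ equal $\sqrt m$. So if a matrix of rank $k$ is entrywise within $1/2$ of $W$, then $(m-k)m\le m^2/4$ by the Eckart--Young theorem. Thus $R_{\ell_p}(m,\delta)\ge3m/4$ for $\delta=m^{-1/p}/2$.

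The space $\ell_p$ has $\sigma(\tau)\le p\tau^2$ \cite[Section 1.e]{LT79}. Put $\tau=\delta/(4p)$. Our choice of $m$ gives $\veps\le\delta\tau/4$, so $2(\veps+\sigma(\tau))/\tau\le\delta$. Since $3m+1\le n$, Lemma~\ref{lem:conv} gives $k_{\ell_p}(n,\veps)\ge3m/4$.
\end{proof}

\end{document}
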